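\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb,hyperref}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\ep{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf \LARGE Elliptic Weingarten graphs: curvature estimates,\\[0.2cm] regularity and the Dirichlet problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\footnote[0]{\noindent \emph{Mathematics Subject Classification}: 53A10, 53C42, 35J60, 35B45.\\
\emph{Keywords}: Weingarten surfaces, Dirichlet problem, curvature estimates, non-uniform ellipticity, rotational surfaces, viscosity solutions.}

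\begin{quote}
{\small \noindent {\bf Abstract}\hspace*{0.1cm}
We determine the elliptic Weingarten equations $\kappa_2=f(\kappa_1)$ for which the Dirichlet problem for graphs in $\R^3$ is classically solvable, assuming neither uniform ellipticity nor concavity. If $f$ is defined on all of $\R$, the problem is solvable on a bounded $C^2$ domain for all continuous data exactly when the boundary has curvature at least $|f(0)|$, and every viscosity solution is of class $C^2$. If $f$ is not defined on all of $\R$, solvability fails on every sufficiently small $C^2$ domain. The main step is an interior curvature estimate, proved by comparison with small necks of rotational examples.}
\end{quote}

\section{Introduction}

Let $\Sigma$ be an oriented surface in $\R^3$ with principal curvatures $\kappa_1,\kappa_2$. One calls $\Sigma$ an \emph{elliptic Weingarten surface} if
\begin{equation}\label{eq:W}
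\kappa_2=f(\kappa_1),
\end{equation}
where $f$ is a decreasing involution of an interval $I_f\subset\R$; see Definition \ref{def:W}. The choice $f(t)=2H-t$ gives the surfaces of constant mean curvature (CMC). In general, \eqref{eq:W} is a fully nonlinear elliptic equation $Q[u]=0$ for a graph $z=u(x_1,x_2)$.

The basic existence question for this equation is the \emph{Dirichlet problem}. Given a bounded domain $\Omega\subset\R^2$ and $\varphi\in C^0(\partial\Omega)$, find $u\in C^2(\Omega)\cap C^0(\overline\Omega)$ with
\begin{equation}\label{eq:D}
Q[u]=0 \ \text{ in }\Omega,\qquad u=\varphi \ \text{ on }\partial\Omega .
\end{equation}
For CMC graphs the answer is classical. By the work of Rad\'o \cite{Ra}, Finn \cite{Fi} and Serrin \cite{Se}, problem \eqref{eq:D} is solvable for every $\varphi$ if and only if $\partial\Omega$ has curvature at least $2|H|$.

The fully nonlinear theory has relied on additional structure. Under concavity and further hypotheses on the curvature function, the problem was studied by Caffarelli, Nirenberg and Spruck \cite{CNS} and by Trudinger \cite{Tr}, among others. Without concavity, the closest results that we know assume \emph{uniform ellipticity}, that is, $I_f=\R$ and $f$ globally Lipschitz. In that case Fern\'andez, G\'alvez and Mira \cite{FGM} proved a curvature estimate, and Barbieri, G\'alvez, Lian and Zhang \cite{BGLZ} treated the Dirichlet problem on strictly convex domains. See also Benedetti \cite{Be} for exterior domains.

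The obstacle to going further is the estimate for second derivatives. For an equation such as $\kappa_2=-\log(1+\kappa_1)$, ellipticity degenerates when the curvature is large, and it is lost altogether in a blow-up limit. Our purpose is to remove this obstacle. We prove that the Rad\'o--Finn--Serrin theorem holds for \emph{every} equation with $I_f=\R$, with $|f(0)|$ in the place of $2|H|$, and for no other equation.

The idea comes from the work of Fern\'andez and Mira \cite{FM} on the halfspace theorem. Their phase space analysis shows that a single function $\cG$ decides whether the necks of the rotational examples can be shrunk to a point with flattening ends, or whether singular examples appear instead. They then use the examples of both kinds as comparison surfaces. Boundary value problems are not considered in \cite{FM}, but the same alternative turns out to govern them: shrinking necks give the curvature estimate, and singular examples give the obstruction.

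The paper is organized as follows.

In Section \ref{sec:eq} we write the equation for graphs and collect the standard facts that we need.

In Section \ref{sec:rot} we parametrize the rotational examples by their Gauss map. The new observation is that, when $I_f=\R$, the function $\cG$ is unbounded at one end at least (Lemma \ref{lem:G}). This provides arbitrarily small necks with large Gauss image (Proposition \ref{pro:neck}). When $0\in I_f\neq\R$, we glue two singular examples into a solution with a crease (Proposition \ref{pro:crease}).

In Section \ref{sec:est} we prove the interior curvature estimate (Theorem \ref{th:curv}). Bounding the curvature by counting tangencies with a model surface goes back to Finn and Osserman \cite{FO}, and tangent families of solutions were used for Weingarten surfaces by G\'alvez and Mira \cite{GM}. Our passage from injectivity to a derivative bound is akin to the use of difference quotients in \cite{ACFJK}. We also prove an interior gradient estimate (Theorem \ref{th:grad}) by adapting the method of Korevaar \cite{Ko}.

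In Sections \ref{sec:ex} and \ref{sec:non} we prove existence and non-existence, with barriers modelled on those of \cite{Fi,Se}. The outcome is Theorem \ref{th:main}.

In Section \ref{sec:reg} we show that, among the equations satisfied by a plane or a cylinder, those with $I_f=\R$ are exactly the ones whose viscosity solutions are all classical (Theorem \ref{th:reg}).

\section{The elliptic Weingarten equation for graphs}\label{sec:eq}

\begin{definition}\label{def:W}
An \emph{elliptic Weingarten equation} is a relation \eqref{eq:W}, where $I_f$ is an open interval and $f:I_f\to I_f$ is decreasing and locally Lipschitz, satisfies $f\circ f={\rm Id}$, and has closed graph in $\R^2$.
\end{definition}

This includes the equations of \cite{FGM,FM}. The interval $I_f$ is $\R$, $(b,\infty)$ or $(-\infty,b)$, with $b\in\R$. Let $\alpha$ be the fixed point of $f$. If $0\in I_f$ we put $\rho:=f(0)$. Then either $\alpha=\rho=0$, or $\alpha$ and $\rho$ have the same sign and $|\alpha|<|\rho|$.

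We write $dN=-A\,dX$ for the shape operator $A$ of an immersion $X$ with unit normal $N$, and we orient graphs upwards. Replacing $u$ by $-u$ replaces $f(t)$ by $-f(-t)$; we call this a \emph{reflection}. Norms of matrices are operator norms, and $D_r$ is the open disk of radius $r$ centered at the origin.

\subsection{The operator}
For a symmetric $2\times2$ matrix $A$, let $q(A)\geq0$ be half the difference of its eigenvalues. Equation \eqref{eq:W} can be written as $\frac12\tr A=h(q(A))$, where $h:[0,\infty)\to\R$ has Lipschitz constant less than $1$ on each bounded interval. Put
$$\cF(A):=\tfrac12\tr A-h(q(A)),$$
and let $\cF(\lambda,\mu)$ denote its value on ${\rm diag}(\lambda,\mu)$. The function $q$ is a seminorm, $\|A\|=\frac12|\tr A|+q(A)$, and $q(P)\leq\frac12\tr P$ if $P\geq0$. Hence
\begin{equation}\label{eq:ell}
|\cF(A)-\cF(B)|\leq\|A-B\|,\qquad \cF(A+P)-\cF(A)\geq c\tr P\quad\text{for }P\geq0,
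\end{equation}
where $c>0$ depends only on $f$ and on a bound for $\|A\|$ and $\|A+P\|$. If $I_f=(b,\infty)$, comparison with ${\rm diag}(t,f(t))$ for large $t$ gives
\begin{equation}\label{eq:b}
\cF(\lambda,\mu)<0\quad\text{whenever }\min\{\lambda,\mu\}\leq b.
\end{equation}

For $p\in\R^2$ let $W=(1+|p|^2)^{1/2}$ and $\gamma=(I+p\otimes p)^{-1/2}$. Consider a graph $X(x)=(x,u(x))$, with $p=Du$ and $S=D^2u$. In the orthonormal frame $dX\circ\gamma$, its shape operator is
$$A(p,S)=W^{-1}\gamma S\gamma,\qquad\text{so that}\qquad \|S\|\leq W^3\|A(p,S)\|.$$
We set $Q(p,S):=\cF(A(p,S))$ and $Q[u]:=Q(Du,D^2u)$.

\subsection{Truncations}
Let $\cK(L,J):=\{(p,S):|p|\leq L,\ \|S\|\leq J\}$. By \eqref{eq:ell}, there is $\Lambda=\Lambda(f,L,J)\geq1$ such that
\begin{equation}\label{eq:str}
Q(p,S)-Q(p',S')\leq\cP(S-S')+\Lambda|p-p'|
\end{equation}
on $\cK(L,J)$. Here $\cP(S)=\Lambda\tr S^+-\Lambda^{-1}\tr S^-$ is Pucci's operator, where $S=S^+-S^-$ is the decomposition into positive and negative parts. Define
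$$Q_{L,J}(p,S):=\min_{(p',S')\in\cK(L,J)}\big\{Q(p',S')+\cP(S-S')+\Lambda|p-p'|\big\}.$$
This \emph{truncation} agrees with $Q$ on $\cK(L,J)$. Since $\cP$ is subadditive, it satisfies \eqref{eq:str} for all arguments. In particular, if $Q_{L,J}(p,S)=Q_{L,J}(p,S')$, then $\cP(\pm(S-S'))\geq0$, and so
\begin{equation}\label{eq:qc}
\|S-S'\|^2\leq-\Lambda^2\det(S-S').
\end{equation}

Truncations fall under the classical theory of uniformly elliptic equations in two variables.

\begin{theorem}[\cite{Ni}; {\cite[Section 17.3]{GT}}]\label{th:Ni}
Let $E(p,S)$ satisfy \eqref{eq:str} for all arguments.
\begin{enumerate}
\item If $\Omega\subset\R^2$ is a bounded convex domain and $\varphi\in C^0(\partial\Omega)$, there is $u\in C^2(\Omega)\cap C^0(\overline\Omega)$ with $E(Du,D^2u)=0$ in $\Omega$ and $u=\varphi$ on $\partial\Omega$.
\item There is $\beta\in(0,1)$ such that every bounded $C^2$ solution on a domain satisfies a $C^{2,\beta}$ bound on each compact subset. The bound depends only on $E$, on $\sup|u|$, and on the two sets.
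\end{enumerate}
\end{theorem}

This is usually stated for smooth $E$. The estimates depend on $E$ only through $\Lambda$ and $E(0,0)$, so the Lipschitz case follows by mollification and uniqueness.

\subsection{Comparison}
A continuous function $w$ is a \emph{viscosity subsolution} if $Q[v]\geq0$ at each point where a $C^2$ function $v$ touches $w$ from above. Supersolutions are defined symmetrically, and a \emph{viscosity solution} is both. Classical subsolutions and supersolutions are viscosity ones.

\begin{lemma}\label{lem:comp}
Let $\Omega$ be a bounded open set and $u,w\in C^0(\overline\Omega)$. If $u\in C^2(\Omega)$, $Q[u]\leq0$, and $w$ is a viscosity subsolution, then $w-u$ attains its maximum on $\partial\Omega$. The symmetric statement for supersolutions also holds, and so do both statements for $Q_{L,J}$.
\end{lemma}

\begin{proof}
Otherwise, there is $\Omega'\Subset\Omega$ such that the maximum of $w-u$ over $\overline{\Omega'}$ exceeds its maximum over $\partial\Omega'$. Choose $\cK(L,J)$ containing in its interior the values of $(Du,D^2u)$ on $\overline{\Omega'}$, and let $\Lambda$ be its constant. For small $\ep>0$, \eqref{eq:str} shows that $v=u-\ep\exp(2\Lambda^2x_1)$ has $Q[v]<0$ in $\Omega'$. But $w-v$ still has an interior maximum, a contradiction. The other cases are identical.
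\end{proof}

\section{Rotational examples: small necks and creases}\label{sec:rot}

In this section we assume that $0\in I_f$. Consider the intervals
$$I^+:=I_f\cap(\max\{0,\rho\},\infty),\qquad I^-:=I_f\cap(-\infty,\min\{0,\rho\}).$$
They are interchanged by $f$. On each of them $\lambda f(\lambda)<0$, and $|f(\lambda)|$ increases with $|\lambda|$. Following \cite{FM}, we define on $I^\pm$
\begin{equation}\label{eq:G}
\ell(\lambda):=\exp\int^\lambda\frac{dt}{f(t)-t},\qquad \cG(\lambda):=\lambda\,\ell(\lambda),
\end{equation}
for a fixed choice of primitives. Up to a constant factor, $\ell(\lambda)$ is the distance to the axis at the points of a rotational example where the parallel has normal curvature $\lambda$. We have
\begin{equation}\label{eq:Gp}
\frac{\cG'(\lambda)}{\cG(\lambda)}=\frac{f(\lambda)}{\lambda\,(f(\lambda)-\lambda)}.
\end{equation}
So $\cG$ is a $C^1$ diffeomorphism of $I^\pm$ onto its image, and $|\cG|$ increases with $|\lambda|$.

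\subsection{Parametrization by the Gauss map}
Fix $a\in\S^2$. Write each unit vector $N\neq\pm a$ as
$$N=\sin\psi\,a+\cos\psi\,\omega,\qquad \omega\perp a,\quad|\omega|=1,\quad|\psi|<\pi/2.$$
Choose one of $I^\pm$, a constant $c_0\neq0$, and an interval of latitudes $\psi$ on which $c_0\cos\psi\in\cG(I^\pm)$. Define $\lambda(\psi)\in I^\pm$, $\mu(\psi)$ and $\zeta(\psi)$ by
\begin{equation}\label{eq:lmz}
\cG(\lambda)=c_0\cos\psi,\qquad\mu=f(\lambda),\qquad\zeta'=\frac{\cos\psi}{\mu},
\end{equation}
and set
\begin{equation}\label{eq:Y}
Y(N):=-\frac{\cos\psi}{\lambda}\,\omega-\zeta\,a.
\end{equation}

\begin{lemma}\label{lem:Y}
The map $Y$ is $C^1$, and $dY_N=-B^{-1}$. Here $B$ is the symmetric endomorphism of $N^\perp$ with eigenvalue $\lambda$ along the parallel and $\mu$ along the meridian. Thus $Y$ describes a rotational $C^2$ surface with unit normal $N$ and shape operator $B$, and $\cF(B)=0$.
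\end{lemma}

\begin{proof}
Along parallels, clearly $dY=-dN/\lambda$. By \eqref{eq:Gp}, $\lambda'=-\tan\psi\,\lambda(\mu-\lambda)/\mu$, which gives
\begin{equation}\label{eq:rad}
\Big(\frac{\cos\psi}{\lambda}\Big)'=-\frac{\sin\psi}{\mu}.
\end{equation}
Hence $\partial_\psi Y=-(\cos\psi\,a-\sin\psi\,\omega)/\mu=-\partial_\psi N/\mu$. The surface is $C^2$ because its unit normal is $C^1$.
\end{proof}

\subsection{Small necks}
It is shown in \cite[Section 4]{FM} that singular rotational examples occur at an end of $I_f$ precisely when $\cG$ is bounded at that end. For $I_f=\R$, this cannot happen at both ends.

\begin{lemma}\label{lem:G}
If $I_f=\R$, then $\cG$ is unbounded on at least one of $I^+$, $I^-$.
\end{lemma}

\begin{proof}
Let $\lambda\in I^+$ and $\mu=f(\lambda)$. Since $f(\mu)=\lambda$, \eqref{eq:G} gives
$$d\log\big(\ell(\lambda)\ell(\mu)\big)=\frac{d\lambda}{\mu-\lambda}+\frac{d\mu}{\lambda-\mu}=-d\log(\lambda-\mu)$$
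almost everywhere. The functions involved are locally Lipschitz, so there is a constant $C>0$ with
$$|\cG(\lambda)\,\cG(\mu)|=C\,\frac{\lambda|\mu|}{\lambda+|\mu|}.$$
If $I_f=\R$, then $|\mu|\to\infty$ as $\lambda\to\infty$, and the right-hand side tends to infinity.
\end{proof}

\begin{proposition}[{\bf Small necks}]\label{pro:neck}
Assume that $I_f=\R$, and let $L,r>0$. There are $T=T(f,L,r)$ and maps $Y_a$ of the form \eqref{eq:Y}, for $a\in\S^2$, defined near the band
$$\{N\in\S^2:\cos\psi\geq(1+L^2)^{-1/2}\},$$
which satisfy $|Y_a|<r/2$ and $\|B\|\leq T$ on that band. The functions $\lambda,\mu,\zeta$ of $\psi$ do not depend on $a$, and $\lambda\mu<0$.
\end{proposition}

\begin{proof}
We work in an interval $I^\pm$ where $\cG$ is unbounded. Pick $\lambda_1$ in it with $|\lambda_1|>2/r$ and $|f(\lambda_1)|>2/r$. There is $\lambda_0$ in the same interval with
$$\cG(\lambda_0)=(1+L^2)^{1/2}\,\cG(\lambda_1).$$
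Take $c_0=\cG(\lambda_0)$ and $\zeta(0)=0$. On the band, $\lambda(\psi)$ lies between $\lambda_1$ and $\lambda_0$. So $\|B\|\leq T:=\max\{|\lambda_0|,|f(\lambda_0)|\}$. Moreover, $|\zeta|\leq|\sin\psi|/|f(\lambda_1)|$, and therefore $|Y_a|\leq\max\{1/|\lambda_1|,1/|f(\lambda_1)|\}<r/2$.
\end{proof}

\subsection{Creases}
If $I_f\neq\R$, there are rotational examples that end along a singular circle, such as the singular special catenoids of \cite{FM}. We glue one of them to its mirror image.

\begin{proposition}[{\bf Creases}]\label{pro:crease}
Assume that $0\in I_f\neq\R$. Then there is a Lipschitz viscosity solution $u_0$ on a disk $D_{r_0}$ that is not differentiable at any point of $\{x_1=0\}$.
\end{proposition}

\begin{proof}
After a reflection, $I_f=(b,\infty)$ with $b<0$. The integrand in \eqref{eq:G} is bounded near $b$, so $\cG$ has a finite negative limit $\cG(b)$ at this endpoint of $I^-$.

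Take $c_0=\sqrt2\,\cG(b)$ in \eqref{eq:lmz}, with $\psi$ slightly greater than $\pi/4$ and $\zeta(\pi/4)=0$. Then $\lambda\to b$ as $\psi\to\pi/4$, and $\zeta$ is increasing. The normal $N$ points away from the axis. By \eqref{eq:rad}, the distance $\cos\psi/|\lambda|$ to the axis is a function $\xi(\zeta)$ with $\xi'=\tan\psi$. Thus $\xi\in C^1([0,\delta))\cap C^2((0,\delta))$ for some $\delta>0$, with
$$\xi(0)=d_0:=\frac{1}{\sqrt2\,|b|},\qquad\xi'(0)=1.$$
For $r_0<\min\{\delta,d_0\}$ define on $D_{r_0}$
$$u_0(x_1,x_2):=\sqrt{\xi(|x_1|)^2-x_2^2}.$$
By Lemma \ref{lem:Y} with $a=\pm e_1$, this is a classical solution where $x_1\neq0$.

Along $x_1=0$ the derivative $\partial_1u_0$ has a positive jump. So no $C^2$ function touches $u_0$ from above there.

Suppose that a $C^2$ function $v$ touches $u_0$ from below at $(0,y)$, and let $\omega=(0,y,u_0(0,y))/d_0$. The section of the graph of $v$ by the plane $x_1=0$ touches a circle of radius $d_0$ from below. Its curvature vector is therefore $k\omega$, with $k\leq-1/d_0$. The unit normal of the graph of $v$ has the form $\sin\psi\,e_1+\cos\psi\,\omega$, and the inequality $|\partial_1v|\leq\partial_1u_0(0^+,y)$ means that $|\psi|\leq\pi/4$. By Meusnier's theorem, the graph of $v$ has a normal curvature
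$$k\cos\psi\leq-\frac{1}{\sqrt2\,d_0}=b.$$
Hence $Q[v]<0$ at $(0,y)$, by \eqref{eq:b}.
\end{proof}

\section{Interior estimates}\label{sec:est}

\subsection{The curvature estimate}
The next theorem is the core of the paper. For use in Section \ref{sec:ex}, we state it also for the truncated equations.

\begin{theorem}\label{th:curv}
Assume that $I_f=\R$. Let $L,r>0$, and let $T=T(f,L,r)$ be as in Proposition \ref{pro:neck}. Let $u$ be $C^2$ near $\overline{D_r}$, with $|Du|\leq L$ on $\overline{D_r}$. Suppose that $Q[u]=0$, or that $Q_{L,J}[u]=0$ for some $J\geq(1+L^2)^{3/2}T$. Then the principal curvatures of the graph of $u$ at the origin satisfy $|\kappa_i|\leq T$.
\end{theorem}

\begin{proof}
If $Q[u]=0$, then $Q_{L,J}[u]=0$ on $\overline{D_r}$ for all large $J$. So it suffices to treat the second case.

Let $X(x)=(x,u(x))$, let $N$ and $A$ be its normal and shape operator, and let $\Pi:\R^3\to\R^2$ be the vertical projection. We compare $X$ with the necks whose axes are horizontal. Put $a_\theta=(\cos\theta,\sin\theta,0)$ for $\theta\in\R/2\pi\mathbb Z$. Since $\langle N,e_3\rangle\geq(1+L^2)^{-1/2}$, the vector $N(x)$ lies in the band of Proposition \ref{pro:neck} for every axis $a_\theta$. So we can define
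$$\Phi_\theta:\overline{D_r}\to\R^2,\qquad \Phi_\theta(x):=\Pi\big(X(x)-Y_{a_\theta}(N(x))\big).$$
Both $\Phi_\theta(x)$ and $D\Phi_\theta(x)$ are continuous in $(\theta,x)$, and
\begin{equation}\label{eq:close}
|\Phi_\theta(x)-x|<r/2.
\end{equation}
Let $B_\theta(x)$ be the shape operator of $Y_{a_\theta}$ at its point with normal $N(x)$. It acts on the tangent plane of the graph at $X(x)$. By Lemma \ref{lem:Y},
\begin{equation}\label{eq:dPhi}
D\Phi_\theta=\Pi\circ({\rm Id}-B_\theta^{-1}A)\circ dX.
\end{equation}

\smallskip
\noindent{\bf Step 1:} \emph{$\Phi_\theta$ is quasiregular.}
Let $S_\theta(x)$ be the symmetric matrix for which $A(Du(x),S_\theta(x))$ represents $B_\theta(x)$. Then $\det S_\theta<0$, and $\|S_\theta\|\leq(1+L^2)^{3/2}T\leq J$. Hence
$$Q_{L,J}(Du,S_\theta)=\cF(B_\theta)=0=Q_{L,J}(Du,D^2u).$$
So \eqref{eq:qc} applies to $S_\theta-D^2u$. Writing \eqref{eq:dPhi} in the frame $dX\circ\gamma$, we obtain
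$$D\Phi_\theta=S_\theta^{-1}(S_\theta-D^2u).$$
As $S_\theta$ is continuous and has negative determinant on $\overline{D_r}$, it follows that $\|D\Phi_\theta\|^2\leq K\det D\Phi_\theta$ for some constant $K$.

\smallskip
\noindent{\bf Step 2:} \emph{$\Phi_\theta(x)\neq\Phi_\theta(0)$ for $0<|x|\leq r$.}
By \eqref{eq:close}, $|\Phi_\theta(x)-\Phi_\theta(0)-x|<|x|$ on $\partial D_r$. So $\Phi_\theta-\Phi_\theta(0)$ does not vanish on $\partial D_r$, and has winding number one there. By Sto\"ilow's theorem \cite[Section 5.5]{AIM}, a non-constant quasiregular map is the composition of an orientation-preserving homeomorphism with a holomorphic function. Thus its zeros are isolated and have positive index. Consequently, the origin is the only zero of $\Phi_\theta-\Phi_\theta(0)$.

\smallskip
\noindent{\bf Step 3:} \emph{rotating the axis.}
Assume, for a contradiction, that $Av=\kappa v$ at the origin, with $v\neq0$ and $|\kappa|>T$. Scale $v$ so that $e:=\Pi(v)$ is a unit vector. Consider the loops
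$$\sigma_s(\theta):=\frac{\Phi_\theta(se)-\Phi_\theta(0)}{s}\quad(0<s\leq r),\qquad \sigma_0(\theta):=D\Phi_\theta(0)e=\Pi(v-\kappa B_\theta^{-1}v).$$
They depend continuously on $s\in[0,r]$. By Step 2, $\sigma_s$ avoids the origin if $s>0$. By \eqref{eq:close}, $|\sigma_r-e|<1$, so $\sigma_r$ has winding number zero around the origin.

Since $\|B_\theta\|\leq T<|\kappa|$, we have $|\kappa B_\theta^{-1}v|>|v|$. As $\Pi$ is an isomorphism on the tangent plane, $\sigma_0$ also avoids the origin, and up to sign it has the winding number of the loop $\theta\mapsto B_\theta^{-1}v$ in that plane.

The eigenvalues $1/\lambda$, $1/\mu$ of $B_\theta^{-1}$ have opposite signs, which do not depend on $\theta$. The eigenline of $1/\mu$ is spanned by the tangential part $a_\theta^\top$ of $a_\theta$. Deform the eigenvalues to $\pm1$, keeping their signs. This deforms $B_\theta^{-1}$, through invertible maps, into plus or minus the reflection in that line. The tangent plane is not vertical, so $a_\theta^\top$ makes exactly one turn as $\theta$ does. The reflected image of $v$ then makes two turns. Hence $\sigma_0$ has winding number $\pm2$, which contradicts that it is homotopic to $\sigma_r$ in $\R^2\setminus\{0\}$.
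\end{proof}

\begin{remark}\label{rem:sharp}
No such estimate holds if $I_f=(b,\infty)$ with $b<0$. In \eqref{eq:lmz}, take $a=e_1$, $c_0=\cG(\lambda_0)$ with $\lambda_0\downarrow b$, and $|\psi|\leq\psi_1$ for a small fixed $\psi_1$. These necks have radius greater than $1/|b|$, their profiles have slope at most $\tan\psi_1$, and their lengths stay away from zero. So their tops are graphs over a fixed disk, with uniformly bounded gradient. However, their curvature $f(\lambda_0)$ at the center tends to infinity.
\end{remark}

\subsection{The gradient estimate}
Korevaar's method \cite{Ko} uses ellipticity at one point only. We observe that the curvature is automatically bounded at that point. We use a finite perturbation of the graph, so that third derivatives are not needed.

\begin{theorem}\label{th:grad}
Assume that $0\in I_f$, and let $M,r>0$. There is $C=C(f,M,r)$ with the following property. If $u$ is a $C^2$ solution of $Q[u]=0$ near $\overline{D_r}$, and $|u-u(0)|\leq M$ on $\overline{D_r}$, then $|Du(0)|\leq C$.
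\end{theorem}

\begin{proof}
We may assume that $u(0)=0$. Fix $\ep_0>0$ with $[-\ep_0,\ep_0]\subset I_f$. There is $C_0=C_0(f)$ such that $\|A\|\leq C_0$ at every point where some principal curvature lies in $[-\ep_0,\ep_0]$. Define on $\R^3$
$$\chi(x,z):=\frac{z+M}{2M}-\frac{|x|^2}{r^2},\qquad\eta:=e^{K\chi}-1,$$
where $K=K(f,M,r)\geq1$ will be fixed at the end. On the graph we have $\chi\leq1$, with $\chi\leq0$ over $\partial D_r$ and $\chi=1/2$ over the origin. Also, $|D\chi|,\|D^2\chi\|\leq C_1=C_1(M,r)$ over $\overline{D_r}$. It suffices to bound
$$m:=\max_{\overline{D_r}}\ \eta(X)\,|Du|.$$

Assume that $m$ is large in terms of $f,M,r,K$, and let $x_0$ be any point where it is attained. Then $x_0\in D_r$, $\eta(X(x_0))>0$, and $|Du(x_0)|\geq me^{-K}$. Let $\nabla$ denote the gradient on the graph. Differentiating $\chi$ along the unit tangent vector $(Du/|Du|,|Du|)/W$, we see that for large $m$
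\begin{equation}\label{eq:x0}
\frac{|Du|}{W}\geq\frac12,\qquad|\nabla\chi|\geq\frac1{4M}\qquad\text{at }x_0.
\end{equation}
The function $\nu=\langle N,e_3\rangle$ satisfies $|Du|^2=\nu^{-2}-1$ and $\nabla\nu=-Ae_3^\top$. Since $x_0$ is a critical point of $\eta|Du|$, at that point
$$\frac{|Ae_3^\top|}{|e_3^\top|}=\nu\sqrt{1-\nu^2}\,\frac{|\nabla\eta|}{\eta}\leq\frac{|\nabla\eta|}{m}\leq\frac{C_1Ke^K}{m}\leq\ep_0.$$
So some principal curvature lies in $[-\ep_0,\ep_0]$, and $\|A(x_0)\|\leq C_0$.

For small $\ep>0$, let $(x_\ep,e_\ep)$ maximize
$$\Theta_\ep(x,e):=u\big(x+\ep\,\eta(X(x))\,e\big)-u(x)$$
over all $x\in\overline{D_r}$ with $\eta(X(x))\geq0$ and all unit vectors $e\in\R^2$. We have $\Theta_\ep/\ep\to\eta\langle Du,e\rangle$ uniformly. Hence, along a sequence $\ep\to0$, the points $x_\ep$ converge to a point $x_0$ as above, and $e_\ep\to Du(x_0)/|Du(x_0)|$.

Near $x_\ep$, the surface $X_\ep:=X+\ep\,\eta(X)\,e_\ep$ is a graph. When raised by $\Theta_\ep(x_\ep,e_\ep)$, it touches the graph of $u$ from above. So its shape operator $A_\ep$ at $x_\ep$ satisfies $\cF(A_\ep)\geq0$.

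We now compute $A_\ep$. Use coordinates in which $\{X_1,X_2\}$ is orthonormal and $X_{ij}=A_{ij}N$ at $x_\ep$. Up to terms $O(\ep^2)$, the fundamental forms of $X_\ep$ at that point are
$$\delta_{ij}+\ep\big(\eta_i\langle e_\ep,X_j\rangle+\eta_j\langle e_\ep,X_i\rangle\big),\qquad A_{ij}+\ep\langle e_\ep,N\rangle\big(D^2\eta(X_i,X_j)+A_{ij}\langle D\eta,N\rangle\big).$$
Thus, in an orthonormal frame,
$$A_\ep=A+\ep\,e^{K\chi}\big(K^2\langle e_\ep,N\rangle\,\nabla\chi\otimes\nabla\chi+E\big)+O(\ep^2),\qquad\|E\|\leq(3\|A\|+1)C_1K.$$
For small $\ep$, \eqref{eq:x0} and the bound on $A(x_0)$ give $\langle e_\ep,N\rangle\leq-1/3$, $|\nabla\chi|\geq1/(5M)$ and $\|A\|\leq C_0+1$ at $x_\ep$. Let $c$ be the constant in \eqref{eq:ell} for matrices of norm at most $C_0+2$. Since $\cF(A)=0$, we get
$$\cF(A_\ep)\leq\ep\,e^{K\chi}\Big(-\frac{cK^2}{75M^2}+(3C_0+4)C_1K\Big)+O(\ep^2).$$
Fix $K$ so that the bracket is negative. Then $\cF(A_\ep)<0$ for small $\ep$, a contradiction. So $m$ is bounded in terms of $f,M,r$.
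\end{proof}

\begin{corollary}\label{co:compact}
Assume that $I_f=\R$. Every uniformly bounded sequence of $C^2$ solutions of $Q[u]=0$ on a domain has a subsequence that converges in $C^2$, on compact sets, to a solution.
\end{corollary}

\begin{proof}
By Theorems \ref{th:grad} and \ref{th:curv}, over each compact set the pairs $(Du,D^2u)$ lie in a fixed $\cK(L,J)$. There the functions solve $Q_{L,J}[u]=0$, and Theorem \ref{th:Ni}(2) applies.
\end{proof}

\section{The Dirichlet problem: existence}\label{sec:ex}

Throughout this section, $I_f=\R$. We say that a bounded convex domain $\Omega$ is \emph{$\rho$-convex} if either $\rho=0$, or each point of $\partial\Omega$ lies on a circle of radius $1/|\rho|$ that encloses $\Omega$. No smoothness of $\partial\Omega$ is required. By Blaschke's rolling theorem, a bounded $C^2$ domain is $\rho$-convex if and only if its boundary has curvature at least $|\rho|$ with respect to the inner normal.

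\begin{lemma}\label{lem:lip}
Let $\Omega$ be $\rho$-convex and $\varphi\in C^2(\R^2)$. There are $L,J_0>0$ such that, for every $J\geq J_0$, the solution of $Q_{L,J}[u]=0$ in $\Omega$ with $u=\varphi$ on $\partial\Omega$ satisfies $|Du|\leq L$.
\end{lemma}

\begin{proof}
We first construct barriers for $Q$, and choose $L,J_0$ afterwards.

There is a solution $u_*$ of $Q[u_*]=0$ that is smooth on $\overline\Omega$. If $\alpha=0$, take $u_*=0$. If $\alpha\neq0$, take a piece of a sphere of radius $1/|\alpha|>1/|\rho|$. Put $M:=1+2\max_{\overline\Omega}|\varphi-u_*|$.

Fix $x_0\in\partial\Omega$. Let $d$ be the distance to an enclosing circle of radius $1/|\rho|$ through $x_0$, or to a support line at $x_0$ if $\rho=0$. Let $n=Dd$, and let $\tau$ be a unit vector orthogonal to $n$. In the part of $\Omega$ where $2|\rho|d\leq1$ we have
$$D^2d=-k\,\tau\otimes\tau,\qquad|\rho|\leq k\leq2|\rho|.$$
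For constants $\sigma,\ep>0$ define
$$\vartheta(t):=\sigma^{-1}\log(1+t/\ep),\qquad\delta:=\ep(e^{\sigma M}-1),\qquad w^\pm:=\varphi\pm\vartheta(d)\ \text{ on }\Omega\cap\{d<\delta\}.$$
Then $\vartheta(\delta)=M$ and $\vartheta''=-\sigma\vartheta'^2$. For fixed $\sigma$, letting $\ep\to0$ makes $\delta$ small and $s:=\vartheta'(d)$ uniformly large.

Below, $O(\cdot)$ involves only $\rho$ and the $C^2$ norm of $\varphi$ on $\overline\Omega$. We have $p=Dw^\pm=\pm sn+O(1)$ and $W=s+O(1)$. From $|\gamma v|^2=|v|^2-\langle p,v\rangle^2/W^2$ we get $|\gamma\tau|^2=1+O(s^{-2})$ and $|\gamma n|^2\geq W^{-2}$. So, with $e=\gamma\tau/|\gamma\tau|$, the shape operator of the graph of $w^\pm$ is
$$\mp(k\,e\otimes e+P)+O(1/s),\qquad P:=\frac{\sigma s^2}{W}\,\gamma n\otimes\gamma n\geq0,\qquad\tr P\geq\frac{\sigma}{8s}.$$
As $k\geq|\rho|$ and $\cF(\rho,0)=0$, we have $\cF(-k,0)\leq0\leq\cF(k,0)$.

Suppose that $s\geq\sigma$. Apply \eqref{eq:ell} to the multiple of $P$ with trace $\sigma/(8s)$, and use monotonicity for the rest of $P$. This gives
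$$\pm Q[w^\pm]\leq\frac{C-c\sigma/8}{s},$$
with $C$ and $c>0$ independent of $\sigma,\ep,x_0$. Fix $\sigma>8C/c$, and then fix $\ep$ small. We obtain $Q[w^+]<0<Q[w^-]$.

Now choose $L\geq\vartheta'(0)+\max_{\overline\Omega}|D\varphi|$ and $J_0$ so that $\cK(L,J_0)$ contains the first and second derivatives of $u_*$ and of all the $w^\pm$. For $J\geq J_0$, these functions are also barriers for $Q_{L,J}$. Lemma \ref{lem:comp} gives first $|u-\varphi|\leq M$, by comparison with $u_*$. It then gives $|u-\varphi|\leq\vartheta(d)$ in $\Omega$, by comparison with $w^\pm$. Therefore
$$|u(x)-u(x_0)|\leq L|x-x_0|\qquad\text{for all }x\in\overline\Omega,\ x_0\in\partial\Omega.$$
Finally, for $y\in\R^2$ apply Lemma \ref{lem:comp} to $u(\cdot+y)$ and $u$ on $\Omega\cap(\Omega-y)$. This yields $|u(x+y)-u(x)|\leq L|y|$.
\end{proof}

\begin{theorem}\label{th:exist}
Assume that $I_f=\R$, and let $\Omega$ be $\rho$-convex. Then \eqref{eq:D} has a unique solution for every $\varphi\in C^0(\partial\Omega)$.
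\end{theorem}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:comp}.

Suppose first that $\varphi\in C^2(\R^2)$, and take $L,J_0$ from Lemma \ref{lem:lip}. For $J\geq J_0$, let $u_J$ be the solution of $Q_{L,J}[u_J]=0$ with boundary values $\varphi$ given by Theorem \ref{th:Ni}(1). For $r>0$ put
$$\Omega_r:=\{x\in\Omega:{\rm dist}(x,\partial\Omega)>r\},\qquad J_r:=(1+L^2)^{3/2}\,T(f,L,r).$$
If $J\geq\max\{J_0,J_r\}$, Theorem \ref{th:curv} gives $\|D^2u_J\|\leq J_r$ on $\Omega_r$. So the truncation is not active there, that is, $Q[u_J]=0$ on $\Omega_r$. The $u_J$ are uniformly Lipschitz on $\overline\Omega$. By Corollary \ref{co:compact} and a diagonal argument, a subsequence converges, as $J\to\infty$, to a solution of \eqref{eq:D}.

If $\varphi$ is merely continuous, approximate it uniformly on $\partial\Omega$ by functions $\varphi_j\in C^2(\R^2)$. By Lemma \ref{lem:comp}, the corresponding solutions converge uniformly on $\overline\Omega$. By Corollary \ref{co:compact}, their limit solves \eqref{eq:D}.
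\end{proof}

In particular, Rad\'o's solution of the Plateau problem extends to this setting. If $I_f=\R$ and $f(0)=0$, each Jordan curve that projects one-to-one onto a convex curve of $\R^2$ bounds a unique graph satisfying \eqref{eq:W}.

\section{The Dirichlet problem: non-existence}\label{sec:non}

There are two obstructions. One is located at the boundary, as in the CMC case. The other is interior, and has no CMC counterpart.

\subsection{The boundary obstruction}
We let $k_{\partial\Omega}$ denote the curvature of $\partial\Omega$ with respect to the inner normal.

\begin{proposition}\label{pro:bdry}
Let $\Omega$ be a bounded $C^2$ domain and $x_0\in\partial\Omega$. Assume that $0\notin I_f$, or that $0\in I_f$ and $k_{\partial\Omega}(x_0)<|\rho|$. Then \eqref{eq:D} has no solution for some $\varphi\in C^\infty(\R^2)$.
\end{proposition}

\begin{proof}
After a reflection, $\alpha\geq0$. If $0\in I_f$, then $\rho\geq0$. If $0\notin I_f$, then $I_f=(b,\infty)$ with $b\geq0$, and we set $\rho:=+\infty$. In both cases, \eqref{eq:ell} and \eqref{eq:b} give
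\begin{equation}\label{eq:neg}
\cF(\lambda,0)<0\qquad\text{for all }\lambda<\rho.
\end{equation}

Our barriers are pieces of tori or cylinders. Let $\Gamma$ be a circle or a line, and let $d>0$ be the distance to $\Gamma$ on one of its sides. Let $k(d)$ be the curvature of the level curves of $d$ with respect to $Dd$. The graph of
$$v=-\sqrt{2Rd-d^2},\qquad0<d<R,$$
has principal curvatures $1/R$ and $k(d)(1-d/R)$, and $-R\leq v\leq0$. Let $u$ solve \eqref{eq:D}. The function $u-v$ has no interior maximum at points where $Q[v]<0$. It has no maximum on $\Gamma\cap\Omega$ either, because the derivative of $v$ with respect to $d$ is $-\infty$ there.

Choose $k_0$ with $k_{\partial\Omega}(x_0)<k_0<\rho$. Let $\Gamma_0$ be the circle or line tangent to $\partial\Omega$ at $x_0$ that has curvature $k_0$ with respect to the inner normal. Let $d$ be the signed distance to $\Gamma_0$, positive on the side of that normal. By \eqref{eq:neg}, there is $R_1$ with $\cF(k_0,1/R_1)<0$. Let $U$ be an open disk centered at $x_0$, so small that:
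\begin{enumerate}
\item $\overline U\cap\{d>0\}\subset\Omega$, and $\partial\Omega\not\subset U$;
\item for all small $\ep>0$, the barrier $v_\ep$ with $\Gamma=\{d=\ep\}$ and $R=R_1$ satisfies $Q[v_\ep]<0$ on $\overline U\cap\{d>\ep\}$.
\end{enumerate}
The maximum of $u-v_\ep$ over $\overline U\cap\{d\geq\ep\}$ is then attained on $\partial U$. Letting $\ep\to0$, we obtain
$$\varphi(x_0)\leq\sup_{\Omega\cap\partial U}u+R_1.$$

Next take $\Gamma=\partial U$ with its exterior side, and let $\Delta$ be the diameter of $\Omega$. By \eqref{eq:neg}, there is $R_2\geq2\Delta$ with $\cF(-1/(2\Delta),1/R_2)<0$. On $\Omega\setminus\overline U$ we have $k(d)(1-d/R_2)\leq-1/(2\Delta)$, so the barrier with $R=R_2$ satisfies $Q[v]<0$ there. Hence $u\leq\sup_{\partial\Omega\setminus U}\varphi+R_2$ on $\overline\Omega\setminus U$.

Altogether,
$$\varphi(x_0)\leq\sup_{\partial\Omega\setminus U}\varphi+R_1+R_2.$$
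Since $U,R_1,R_2$ do not depend on $\varphi$, there are smooth data that violate this inequality.
\end{proof}

\subsection{The interior obstruction}
The next result does not depend on the shape of the domain.

\begin{proposition}\label{pro:int}
Assume that $0\in I_f\neq\R$, and let $r_0$ be as in Proposition \ref{pro:crease}. On every domain $\Omega$ of diameter less than $r_0$, problem \eqref{eq:D} has no solution for some Lipschitz function $\varphi$.
\end{proposition}

\begin{proof}
Translate $\Omega$ so that it contains the origin; then $\overline\Omega\subset D_{r_0}$. Take $\varphi=u_0$. By Lemma \ref{lem:comp}, a solution of \eqref{eq:D} would coincide with $u_0$, which is not differentiable at the origin.
\end{proof}

\subsection{Summary}
Theorem \ref{th:exist} and Propositions \ref{pro:bdry} and \ref{pro:int} together give our main result.

\begin{theorem}\label{th:main}
Consider an arbitrary elliptic Weingarten equation \eqref{eq:W}, and let $\Omega\subset\R^2$ be a bounded $C^2$ domain.
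\begin{enumerate}
\item If $I_f=\R$, then \eqref{eq:D} is solvable for every $\varphi\in C^0(\partial\Omega)$ if and only if $k_{\partial\Omega}\geq|f(0)|$ on $\partial\Omega$. The solution is unique.
\item If $I_f\neq\R$, there is $r_0=r_0(f)>0$ such that \eqref{eq:D} has no solution for some $\varphi\in C^0(\partial\Omega)$ whenever $\Omega$ has diameter less than $r_0$.
\end{enumerate}
In particular, the Dirichlet problem is solvable for all continuous data on all sufficiently small disks if and only if $I_f=\R$.
\end{theorem}

\begin{remark}
The restriction on the diameter in item (2) is needed in our proof only when $0\in I_f$ and $k_{\partial\Omega}\geq|f(0)|$. We do not know whether it can be removed in that case. We also make no claim about smoothness up to the boundary in item (1).
\end{remark}

\section{Regularity of viscosity solutions}\label{sec:reg}

The condition $0\in I_f$ says that some plane or circular cylinder satisfies \eqref{eq:W}. For these equations, the results above settle the question of interior regularity.

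\begin{theorem}\label{th:reg}
Assume that $0\in I_f$. The following are equivalent:
\begin{enumerate}
\item $I_f=\R$.
\item Every viscosity solution of $Q[u]=0$ is of class $C^2$.
\item Every Lipschitz viscosity solution of $Q[u]=0$ is of class $C^1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1), and let $w$ be a viscosity solution. Each point of its domain is the center of a $\rho$-convex disk $U$ whose closure lies in the domain. By Theorem \ref{th:exist}, there is a classical solution on $U$ with the boundary values of $w$. By Lemma \ref{lem:comp}, it equals $w$. This proves (2).

Clearly (2) implies (3). Finally, (3) implies (1) by Proposition \ref{pro:crease}.
\end{proof}

When $I_f=\R$, the second derivatives of solutions are locally H\"older continuous, by Theorem \ref{th:Ni}(2). So if $\cF$ is smooth, Schauder theory shows that every viscosity solution is smooth, regardless of the rate at which ellipticity degenerates at infinity.

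\begin{thebibliography}{99}

\bibitem{ACFJK} K. Astala, A. Clop, D. Faraco, J. J\"a\"askel\"ainen, A. Koski, Nonlinear Beltrami operators, Schauder estimates and bounds for the Jacobian, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 34} (2017), 1543--1559.

\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, {\it Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{BGLZ} A.E.M. Barbieri, J.A. G\'alvez, Y. Lian, K. Zhang, Asymptotic behavior at infinity of Weingarten surfaces, preprint (2026), arXiv:2602.14651.

\bibitem{Be} A. Benedetti, The exterior Dirichlet problem for the Weingarten equation, preprint (2026), arXiv:2611.34376.

\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, Nonlinear second-order elliptic equations V. The Dirichlet problem for Weingarten hypersurfaces, {\it Comm. Pure Appl. Math.} {\bf 41} (1988), 47--70.

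\bibitem{FGM} I. Fern\'andez, J.A. G\'alvez, P. Mira, Quasiconformal Gauss maps and the Bernstein problem for Weingarten multigraphs, {\it Amer. J. Math.} {\bf 145} (2023); arXiv:2004.08275.

\bibitem{FM} I. Fern\'andez, P. Mira, Elliptic Weingarten surfaces: singularities, rotational examples and the halfspace theorem, {\it Nonlinear Anal.} {\bf 232} (2023), 113244.

\bibitem{Fi} R. Finn, Remarks relevant to minimal surfaces, and to surfaces of prescribed mean curvature, {\it J. Analyse Math.} {\bf 14} (1965), 139--160.

\bibitem{FO} R. Finn, R. Osserman, On the Gauss curvature of non-parametric minimal surfaces, {\it J. Analyse Math.} {\bf 12} (1964), 351--364.

\bibitem{GM} J.A. G\'alvez, P. Mira, Uniqueness of immersed spheres in three-manifolds, {\it J. Diff. Geom.} {\bf 116} (2020), 459--480.

\bibitem{GT} D. Gilbarg, N.S. Trudinger, {\it Elliptic Partial Differential Equations of Second Order}, Classics in Mathematics, Springer, 2001.

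\bibitem{Ko} N. Korevaar, A priori interior gradient bounds for solutions to elliptic Weingarten equations, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 4} (1987), 405--421.

\bibitem{Ni} L. Nirenberg, On nonlinear elliptic partial differential equations and H\"older continuity, {\it Comm. Pure Appl. Math.} {\bf 6} (1953), 103--156.

\bibitem{Ra} T. Rad\'o, The problem of the least area and the problem of Plateau, {\it Math. Z.} {\bf 32} (1930), 763--796.

\bibitem{Se} J. Serrin, The problem of Dirichlet for quasilinear elliptic differential equations with many independent variables, {\it Philos. Trans. Roy. Soc. London Ser. A} {\bf 264} (1969), 413--496.

\bibitem{Tr} N.S. Trudinger, The Dirichlet problem for the prescribed curvature equations, {\it Arch. Rational Mech. Anal.} {\bf 111} (1990), 153--179.

\end{thebibliography}
\end{document}
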